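\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\inn}{\text{ in }}

\begin{document}

\title{Power-law decay of site percolation at criticality\\ in all doubly periodic graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study site percolation on an arbitrary doubly periodic graph, for example a sandwich $\Z^2\times\{0,\dots,k\}$. We assume neither planarity nor any reflection or rotation symmetry. We prove that the critical one-arm probability decays at least like a power of the distance, and that the box-crossing property holds at every large scale after a linear change of coordinates. Bond percolation is a special case. Periodic graphs of dimension three or more are not covered.
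\end{abstract}

\section{Introduction}

Damron, Newman and Sidoravicius \cite{DNS} showed that critical site percolation on $\Z^2\times\{0,1\}$ has no infinite cluster. They used the fact that two paths in this graph are joined whenever their projections meet. Much more is now known about the qualitative question. Duminil-Copin, Sidoravicius and Tassion \cite{DST} treated bond percolation on all slabs. Kozma and Nitzan \cite{KN} reduced the problem on $\Z^d$ to an inequality, which was proved in 2026 \cite{Led}. The preprints \cite{OAI} treat site percolation on $\Z^3$ and bond percolation on every quasi-transitive graph with $p_c<1$.

These theorems give no rate of decay. For bond percolation on slabs, Newman, Tassion and Wu \cite{NTW} proved the box-crossing property and a power-law bound on the one-arm probability; see also \cite{BS}. Feng \cite{Feng} recently proved a power-law bound for bond percolation on $\Z^d$, and reports a similar preprint of Demin. The arguments of \cite{NTW,Feng} use the symmetries of the lattice. Here we obtain a power law for site percolation on every two-dimensional periodic graph. To our knowledge, no such bound was known for non-planar periodic graphs without symmetry.

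To join paths we use a comparison between a random open path and a fixed one. For bond percolation this comparison, and the way the random path is chosen, are due to Feng \cite{Feng}. We need a version for sites and for several paths, and prove it by adapting a weighted induction of Wu and Yang \cite{WY}. In place of symmetry we use an elementary fact: two plane curves with independent displacements meet for a set of relative shifts of positive area. Adapting the shape of the boxes to the model is in the spirit of Martineau and Tassion \cite{MT}, and steering goes back to Grimmett and Marstrand \cite{GM}.

\subsection{Main results and notation}

A connected, locally finite graph $G=(V,E)$ is \emph{doubly periodic} if there is a map $\pi:V\to\Z^2$ with finite fibres such that, for each $u\in\Z^2$, some automorphism $g_u$ satisfies $\pi(g_ux)=\pi(x)+u$ for all $x$. Examples are $\Z^2\times H$ for any finite connected graph $H$, and any graph on which $\Z^2$ acts freely with finitely many orbits. The line graph of a doubly periodic graph is doubly periodic, so our results include bond percolation.

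Let $\Delta$ be the maximal degree. Choose $R\ge1$ so that $|\pi(x)-\pi(y)|\le R$ for neighbours $x,y$. Choose $L\ge1$ so that vertices with $|\pi(x)-\pi(y)|\le3R$ are at graph distance at most $L$. Under $\PP_p$ the vertices are open independently with probability $p$. Write $\mathcal C_x$ for the open cluster of $x$, and set $\theta(p)=\max_x\PP_p(|\mathcal C_x|=\infty)$ and $p_c=\sup\{p:\theta(p)=0\}$. The usual Peierls arguments give $0<p_c<1$.

\begin{thm}\label{thm:main}
For every doubly periodic graph there are $\alpha>0$ and $C<\infty$ such that, for all $x\in V$ and $r\ge1$,
\[
\PP_{p_c}\big(\,|\pi(y)-\pi(x)|\ge r\text{ for some }y\in\mathcal C_x\big)\le Cr^{-\alpha}.
\]
Moreover $\PP_{p_c}(|\mathcal C_x|\ge n)\le Cn^{-\alpha/2}$ for $n\ge1$, and $\theta(p)\le C(p-p_c)^{\alpha/3}$ for $p\ge p_c$.
\end{thm}

We derive this from a box-crossing estimate. Put $\delta=10^{-10}$. A \emph{frame} is an invertible linear map $M$ of $\R^2$ with $LR\|M\|\le\delta$, and its \emph{area} is $1/|\det M|$. In the frame $M$ we place each vertex $x$ at $M\pi(x)$, so edges have length at most $\delta$. The rectangle $[0,a]\times[0,b]$ is \emph{crossed} if some open path in $\R\times[0,b]$ starts with first coordinate at most $0$ and ends with first coordinate at least $a$. An \emph{$a\times b$ rectangle} is the image of this one under an isometry, with the corresponding notion of crossing.

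\begin{thm}\label{thm:box}
For every doubly periodic graph there are $c>0$ and $A_0<\infty$ with the following property. For each $A\ge A_0$ there is a frame of area $A$ in which every $a\times b$ rectangle $Q$ with $a,b\ge1$ satisfies
\begin{equation}\label{eq:box}
c^{\,a}\le\PP_{p_c}(Q\text{ is crossed})\le1-c^{\,b}.
\end{equation}
\end{thm}

Here is the deduction of Theorem~\ref{thm:main}. Let $M$ and $M'$ satisfy \eqref{eq:box} and have areas $A$ and $KA$. Let $\sigma_1\ge\sigma_2$ be the singular values of $MM'^{-1}$, so that $\sigma_1\sigma_2=K$. A suitable unit square of $M'$ is a $\sigma_1\times\sigma_2$ rectangle of $M$. If $\sigma_2\le10$, a crossing of it contains crossings of at least $K/20-1$ rectangles of size $1\times10$ that are a unit distance apart. Independence then gives $c\le(1-c^{10})^{K/20-1}$. Fix $K$ so large that this is false. Then
\begin{equation}\label{eq:nest}
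|Mz|\ge10\,|M'z|\quad\text{for all }z\in\R^2 .
\end{equation}
Now take frames $M_j$ of area $K^jA_0$ satisfying \eqref{eq:box}. In the frame $M_j$, an open path from the origin to the outside of $[-2,2]^2$ crosses one of four $1\times6$ rectangles, namely $[1,2]\times[-3,3]$ and its quarter turns. By Harris's inequality, none of the four is crossed with probability at least $c^{24}$. This event depends only on vertices with $1/2\le|M_j\pi(y)|\le4$, so by \eqref{eq:nest} these events are independent for different $j$. Since $\|M_j^{-1}\|=K^jA_0\|M_j\|\le K^jA_0$, a connection to distance $3K^jA_0$ has probability at most $(1-c^{24})^j$. This is the first bound, and we may take $\alpha\le1$. The second follows because a disc of radius $r$ contains $O(r^2)$ vertices. For the same reason $\theta(p)\le Cr^{-\alpha}+Cr^2(p-p_c)$, and $r=(p-p_c)^{-1/3}$ gives the third.

One symmetry is enough to remove the change of coordinates. The next statement applies to every graph $\Z^2\times H$ as above.

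\begin{cor}
Suppose that some automorphism $g$ satisfies $\pi\circ g=J\circ\pi$, where $J$ is a quarter turn. Place each vertex $x$ at $\pi(x)$. For all $a,b>0$, the critical crossing probabilities of $an\times bn$ rectangles stay bounded away from $0$ and $1$ as $n\to\infty$.
\end{cor}

\begin{proof}
If $M$ satisfies \eqref{eq:box}, then so does $MJ$. By \eqref{eq:nest}, the ellipse $\{|Mz|\le1\}$ and its quarter turn lie in a common ellipse of $K$ times its area. Hence its eccentricity is bounded. Take the area of $M$ to be a small fixed multiple of $n^2$. In the frame $M$, an $an\times bn$ rectangle becomes a large parallelogram of bounded size and shape. Compare it with a longer, thinner rectangle and with a shorter, wider one, and use \eqref{eq:box}.
\end{proof}

Our results stop short in three respects. Without symmetry, we do not show that the frames have bounded eccentricity. The exponent $\alpha$ depends on $G$. Finally, we do not obtain a power law on all quasi-transitive graphs with $p_c<1$, since our proof uses the crossing of curves in the plane.

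Section~\ref{sec:steer} shows that percolation occurs if clusters can be steered with high probability. Section~\ref{sec:rsw} proves a weak and a strong Russo--Seymour--Welsh (RSW) bound, and then Theorem~\ref{thm:box}. The path comparison is proved in the appendix. We use the Harris and BK inequalities \cite{Gri} throughout. We also use the square-root trick, a consequence of Harris's inequality: if a union of $N$ increasing events has probability at least $1-\e$, then one of them has probability at least $1-\e^{1/N}$.

\section{Steering implies percolation}\label{sec:steer}

Once a frame $M$ is fixed, we write $x$ also for the position of the vertex $x$, draw edges as segments, and identify a region of the plane with the set of vertices in it. The closed disc of centre $z$ and radius $r$ is $B(z,r)$. The \emph{width} of a set in the direction of a unit vector $e$ is the diameter of its image under $\langle e,\cdot\rangle$. Every vector $t$ can be rounded to some $Mu$ with $u\in\Z^2$ and $|M^{-1}t-u|\le1$, and hence $|t-Mu|\le\delta$. To \emph{shift} an event by $t$ is to apply $g_u$. If $K\ge1$, then $M/K$ is again a frame.

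For sets of vertices $X,T,U$, write $X\to T\inn U$ if there is a path from $X$ to $T$ each of whose vertices either belongs to $X$ or is an open vertex of $U$. This event increases with $X$, $T$ and $U$.

We shall enlarge a finite nonempty set $X_0$ by a sequence of \emph{moves}. Before move $i$, knowing the outcomes of the earlier moves, we name a target $T_i$ and a finite set $U_i\supset U_{i-1}$. The move \emph{fails}, and we stop, unless $X_{i-1}\to T_i\inn U_i$. Otherwise it returns a set $X_i$ with these properties:
\begin{itemize}
\item $X_{i-1}\subset X_i\subset X_{i-1}\cup U_i$, and $X_i$ meets $T_i$;
\item $X_i\setminus X_{i-1}$ is open, and each of its vertices is joined to $X_{i-1}$ inside $X_i$.
\end{itemize}

\begin{prop}\label{prop:moves}
There is a randomized rule for choosing the sets $X_i$, which does not look at the states in $X_0$, such that for every $p$ and every possible history of the first $i-1$ moves,
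\[
\PP_p(\text{move $i$ fails}\mid\text{history})\le\PP_p(X_{i-1}\not\to T_i\inn U_i)^{\kappa_i}.
\]
On the right, $X_{i-1}$, $T_i$ and $U_i$ are treated as deterministic. The constant $\kappa_i\in(0,1]$ depends only on $i$ and $\Delta$.
\end{prop}

This is proved in the appendix. Since $(1-q)^{\kappa_i}\le1-\kappa_iq$, the conditional probability of success is at least $\kappa_i\,\PP_p(X_{i-1}\to T_i\inn U_i)$. We write $\kappa=\kappa_2$.

Let $C\ge10$. A frame is \emph{$(C,q)$-steerable at $p$} if
\[
\PP_p\Big(X\to\{y\in B(x,C):\langle e,y-x\rangle\ge1\}\inn B(x,C)\Big)\ge q
\]
for every vertex $x$, every unit vector $e$, and every finite connected set $X\ni x$ not contained in $B(x,1)$. It suffices to check this when $X$ is a path in $B(x,2)$.

\begin{lem}\label{lem:corridor}
Suppose that the frame is $(C,1-\e)$-steerable at $p$. Let $X$ be finite and connected, with diameter greater than $2$. Consider a segment of length $l$ from a vertex of $X$ to a point $z$, and let $U$ be its $(C^2+C)$-neighbourhood. Then
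\[
\PP_p\big(X\to B(z,C^2)\inn U\big)\ge(1-\e^\kappa)^{2l+1}.
\]
\end{lem}

\begin{proof}
Put $\rho=C^2$. Divide the segment by points $z_0,\dots,z_n=z$ at spacing at most $1/2$, with $n\le2l+1$. Let $F_j=\{X\to B(z_j,\rho)\inn U\}$. The event $F_0$ is certain, so it suffices to show that $\PP_p(F_{j+1}\mid F_j)\ge1-\e^\kappa$.

On $F_j$, a first move returns a connected set $X_1$ with a vertex $x\in B(z_j,\rho)$. If $d=|x-z_j|\le\rho-1/2$, then $F_{j+1}$ holds. Otherwise let $e$ point from $x$ to $z_j$. Every $y\in B(x,C)$ with $\langle e,y-x\rangle\ge1$ satisfies
\[
|y-z_j|^2\le d^2-2d+C^2\le(\rho-1/2)^2,
\]
and so lies in $B(z_{j+1},\rho)$. Since $B(x,C)\subset U$, Proposition~\ref{prop:moves} shows that a second move, aimed at $B(z_{j+1},\rho)$, fails with conditional probability at most $\e^\kappa$.
\end{proof}

\begin{prop}\label{prop:criterion}
For each $C\ge10$ there is $\e_*(C)>0$, depending only on $C$ and $\Delta$, such that $\theta(p)>0$ whenever some frame is $(C,1-\e_*)$-steerable at $p$. Consequently no frame is $(C,1-\e_*/2)$-steerable at $p_c$.
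\end{prop}

\begin{proof}
Put $k=\lceil2/\kappa\rceil$, $K=\lceil100k(C^2+C)\rceil$ and $\e_*=\frac12(8K+1)^{-k}$. Suppose that $M$ is $(C,1-\e)$-steerable with $\e\le\e_*$. We claim that $M/K$ is $(C,1-\e/2)$-steerable.

We work in the frame $M$. Let $X$ be a path in $B(x,K+1)$ from $x$ to the outside of $B(x,K)$, and let $e$ be a unit vector. Let $e'$ and $e''$ be the unit vectors at angle $45^\circ$ to $e$. They are orthogonal, so $X$ has width at least $K/2$ in one of these directions, say $e'$. Choose $k$ vertices of $X$ whose $e'$-coordinates differ by at least $3(C^2+C)$. From each, draw a segment of length $4K$ in the direction $e''$. The corresponding neighbourhoods in Lemma~\ref{lem:corridor} are disjoint and lie in $B(x,CK)$, and the discs at their ends lie in $\{\langle e,\cdot-x\rangle\ge K\}$. By independence, $X$ reaches none of these discs with probability at most
\[
\big((8K+1)\e^\kappa\big)^k\le(8K+1)^k\e^2\le\e/2 .
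\]
This proves the claim. Hence $M/K^j$ is $(C,1-2^{-j}\e_*)$-steerable for every $j\ge0$.

Fix a finite connected set $X$ containing a vertex at the origin and a vertex outside $B(0,2)$. Let $F(r)$ be the event that $X\to\{|y|\ge r\}\inn B(0,r+1)$. Suppose that $r\ge2K^j$. On $F(r)$, a first move returns a connected set containing a vertex $x$ with $|x|\ge r$. Steering from $x$ in the direction $x/|x|$ gives
\[
\PP_p\big(F(r+K^j)\mid F(r)\big)\ge1-(2^{-j}\e_*)^\kappa .
\]
At most $2K$ such steps lead from $2K^j$ to $2K^{j+1}$. The product $\prod_j(1-(2^{-j}\e_*)^\kappa)^{2K}$ is positive, so $\theta(p)>0$.

Up to the automorphisms $g_u$, steerability of a given frame involves finitely many events, each depending on finitely many vertices. Thus a frame that is $(C,1-\e_*/2)$-steerable at $p_c$ is $(C,1-\e_*)$-steerable at some $p<p_c$, which is impossible.
\end{proof}

\section{RSW crossing bounds}\label{sec:rsw}

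In this section $\PP=\PP_{p_c}$. Positive constants $c,c_1,\dots$ may depend on $G$, but never on the frame. There are two obstacles. The lattice may prefer one direction, so we must first find frames in which open paths of unit size go in all directions. Such paths may still be too short to be forced to cross one another, so we must lengthen them before we can steer.

Put $w=10^{-4}$. A frame is \emph{balanced} if, for every unit vector $e$, the disc $B(0,1)$ contains an open path of width at least $w$ in the direction $e$ with probability at least $q_0$. Here $q_0>0$ is an absolute constant, chosen in the next proof.

\begin{lem}\label{lem:balanced}
For every large $A$ there is a balanced frame of area $A$.
\end{lem}

\begin{proof}
In any frame, let $f(p)$ be the $\PP_p$-probability that $B(0,1)$ contains an open path of diameter at least $1/2$. Shift this event to each point of $\frac1{10}\Z^2$. An infinite open path produces an infinite path of grid points, with diagonal steps allowed, at all of which the event occurs. The range of dependence is bounded by an absolute constant. By the Peierls argument there is an absolute $q_0>0$ such that $f(p)\le20q_0$ implies $\theta(p)=0$. Since $f$ is continuous, $f(p_c)\ge10q_0$.

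Suppose that no frame of area $A$ is balanced. Call a direction \emph{bad} if it violates the definition. If the vertical direction is bad in $M$, then with probability at least $9q_0$ the unit disc contains an open path of vertical width less than $w$ and horizontal width at least $2/5$. Call such a path \emph{flat}. Suppose that $M'=\operatorname{diag}(1/4,4)M$ is a frame. In $M'$, a flat path has vertical width less than $4w$ and horizontal width at least $1/10$. It lies in one of the nine discs $B((0,j),0.9)$, $|j|\le4$. After a shift, the unit disc of $M'$ contains such an open path with probability at least $q_0$. So every bad direction $e=(e_1,e_2)$ of $M'$ has $|e_1|/10-4w<w$, that is, $|e_1|<1/200$.

Let $M_0$ be $A^{-1/2}$ times a rotation, chosen so that the vertical direction is bad. Obtain $M_{j+1}$ from $M_j'$ by the smallest rotation that makes a bad direction vertical. Let $u_j,v_j$ be the columns of $M_j^{-1}$. Then $(u_{j+1},v_{j+1})$ arises from $(4u_j,v_j/4)$ by a rotation whose sine is at most $1/200$. By induction, $|v_j|\le|u_j|$ and $|u_{j+1}|\ge3|u_j|$. Since $\|M_j\|=\|M_j^{-1}\|/A$, there is a first $j$ with $LR\|M_j\|>\delta/4$. For large $A$, all of $M_0,\dots,M_j$ are frames.

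For this $j$, the ellipse $M_j^{-1}B(0,1)$ has bounded minor axis and contains $O(A)$ vertices, and $|u_j|\ge cA$. A flat path has Euclidean diameter at least $(2/5-w)|u_j|$ in the coordinates $\pi$. It therefore passes through at least $cA$ disjoint cross-sections of the ellipse, each containing a bounded number of vertices. As $p_c<1$, the probability of an open flat path is $O(Ae^{-cA})$. For large $A$ this is less than $9q_0$, a contradiction.
\end{proof}

The next two lemmas take the place of the thin sandwich property of \cite{DNS}.

\begin{lem}\label{lem:touch}
There is $c_1\in(0,1]$ with the following property. Let $X,U$ be finite sets, $T$ any set, and $X^+$ the set of vertices within graph distance $L$ of $X$. Then
\[
\PP(X\not\to T\inn U\cup X^+)\le\PP(\text{no open path in $U$ meets both $T$ and $X^+$})^{c_1}.
\]
\end{lem}

\begin{proof}
Condition on the states outside $X^+$. Let $N$ be the set of $y\in X^+$ that lie in $T$ or have a neighbour joined to $T$ by an open path in $U\setminus X^+$. If all of $N$ is closed, then the event on the right occurs, so its probability is at least $\EE(1-p_c)^{|N|}$. At least $|N|/\Delta^{2L+1}$ vertices of $N$ have disjoint geodesics to $X$, and $X\to T$ if one of these is open. So the left side is at most $\EE(1-p_c^{L+1})^{|N|/\Delta^{2L+1}}$. Jensen's inequality finishes the proof.
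\end{proof}

For a finite connected set $Y$ and a path $\Gamma$, let $K(Y,\Gamma)$ be the set of $t\in\R^2$ such that the drawing of $Y$ meets the drawing of $\Gamma$ translated by $t$. A \emph{chord} of a set is the difference of two points of its convex hull. Let $m(Y,\Gamma)$ be the maximum of $|u\times v|$ over chords $u$ of $Y$ and $v$ of $\Gamma$.

\begin{lem}\label{lem:hit}
\textup{(a)} The area of $K(Y,\Gamma)$ is at least $m(Y,\Gamma)$.

\textup{(b)} Let $r\ge1$, $Y\subset B(x,r)$ and $T\subset\R^2$. Let $\mathcal G$ be a family of paths in $B(0,r)$, at least one of which is open with probability at least $q$. Suppose that, for each $\Gamma\in\mathcal G$, the shifts $t\in K(Y,\Gamma)$ for which $\Gamma+t$ has a vertex in $T$ fill an area at least $a$. Then, with $T^\delta$ the $\delta$-neighbourhood of $T$,
\[
\PP\big(Y\to T^\delta\inn B(x,4r)\big)\ge c\,qa/r^2 .
\]
\end{lem}

\begin{proof}
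(a) By bilinearity, the maximum is attained when $u$ and $v$ are differences of vertices. Take curves $\beta,\gamma$, parametrized by $[0,1]$, in the two drawings with displacements $u$ and $v$. Extend them to $\R$ by $\beta(s+1)=\beta(s)+u$ and $\gamma(s+1)=\gamma(s)+v$. Suppose that $u\times v\ne0$. The continuous map $(s,s')\mapsto\beta(s)-\gamma(s')$ stays within bounded distance of an invertible linear map, so it is onto by Brouwer's fixed point theorem. Hence the translates of $K(Y,\Gamma)$ by $\Z u+\Z v$ cover the plane.

(b) All the shifts in question lie in $B(x,2r)$. By Fubini's theorem, some fixed $t$ is such a shift for an open $\Gamma\in\mathcal G$ with probability at least $cqa/r^2$. Round $t$ to $Mu$. Then $g_u\Gamma$ lies in $B(x,4r)$ and meets $T^\delta$. One of its vertices is within $3R$ of a vertex of $Y$ in the coordinates $\pi$, so it also meets $Y^+$. Now use invariance under $g_u$ and Lemma~\ref{lem:touch}.
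\end{proof}

Put $s=w/1000$ and $c_2=sw/30$. Call a set \emph{fat} if its width in every direction is at least $c_2$. If $Y$ is fat and $\Gamma$ has diameter $d$, then $m(Y,\Gamma)\ge c_2d$.

\begin{lem}\label{lem:fat}
In a balanced frame, let $Y\ni x$ be finite, connected and not contained in $B(x,s/2)$. There is a region $T\subset B(x,4)\setminus B(x,w/4)$ such that $\PP(Y\to T\inn B(x,4))\ge c$, and such that every set that contains $Y$ and meets $T$ is fat.
\end{lem}

\begin{proof}
We may assume that $Y$ is a path in $B(x,s)$ from $x$ to $x+u$, with $|u|\ge s/2$. Let $e$ be a unit vector orthogonal to $u$. A path $\Gamma$ of width at least $w$ in the direction $e$ has $m(Y,\Gamma)\ge sw/2$. Each of its translates has a vertex in $\{|\langle e,\cdot-x\rangle|\ge w/2\}$. So Lemma~\ref{lem:hit} gives the probability bound for $T=B(x,4)\cap\{|\langle e,\cdot-x\rangle|\ge w/3\}$. If $x+u'\in T$ and $v$ is a unit vector, then
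\[
sw/6\le|u\times u'|\le|u|\,|u'\times v|+|u'|\,|u\times v|\le5\max(|u\times v|,|u'\times v|).
\]
This gives fatness.
\end{proof}

\begin{prop}[Weak RSW bound]\label{prop:weak}
There are $C\ge10$ and $q>0$ such that every balanced frame is $(C,q)$-steerable at $p_c$.
\end{prop}

The proof rests on the following lemma.

\begin{lem}\label{lem:grow}
For each $k\ge0$ there are $r_k\ge5$ and $q_k>0$ such that, in every balanced frame and for every unit vector $e$, the disc $B(0,r_k)$ contains an open path of width at least $W_k=(21/20)^kw$ in the direction $e$ with probability at least $q_k$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
Fix $k$ with $W_k\ge10$, and put $C=4r_k$. Let $X_0$ be a path in $B(x,2)$ from $x$ to the outside of $B(x,1)$. By Lemma~\ref{lem:fat}, a first move returns a fat connected set $X_1\subset B(x,4)$ with probability at least $c$.

Let $\Gamma\subset B(0,r_k)$ have width at least $10$ in the direction $e$. Let $\Gamma'$ be a subpath that starts where $\langle e,\cdot\rangle$ is smallest and stops on first reaching distance $1$ from there. The set $K(X_1,\Gamma')\subset K(X_1,\Gamma)$ has area at least $c_2$. For $t$ in this set, $\Gamma+t$ has a vertex with $\langle e,\cdot-x\rangle\ge10-2-4=4$. By Lemmas~\ref{lem:hit} and~\ref{lem:grow} and Proposition~\ref{prop:moves}, a second move reaches $\{\langle e,\cdot-x\rangle\ge1\}$ inside $B(x,C)$ with conditional probability at least $c$.
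\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:grow}]
The case $k=0$ is the definition, with $r_0=5$. Assume the statement for $k$, and rotate the frame so that $e$ is vertical. Put $W=W_k$ and $r=r_k$. Let $\mathcal G$ be the family of paths in $B(0,r)$ with vertical width in $[W,W+\delta]$. With probability at least $q_k$ one of them is open. We attach two such paths, at different heights, to a common open set. Constants $c$ may now depend on $k$, but not on the parameter $\eta$ introduced below.

\smallskip
\emph{The starting set.} Let $O$ be the complement of $B(0,s)$. The unit disc is covered by a bounded number of discs of radius $s/10$ centred in $M\Z^2$. An open path of diameter at least $w$ that meets one of them leaves the concentric disc of radius $s$. Hence the set $S$ of all vertices in $B(0,s/10)$ satisfies $\PP(S\to O\inn B(0,1))\ge c$. For small $\eta>0$, replace $S$ by a minimal subset for which this probability is at least $\eta$. The event is the union of the corresponding events for the single vertices of $S$. So either $|S|=1$ or the probability is less than $2\eta$.

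We make moves from $X_0=S$, the first with $T_1=O$ and $U_1=B(0,1)$. If $|S|=1$, put $Y_i=X_i$. Otherwise every component of $X_i\setminus S$ is open and adjacent to $S$. If two components meet $O$, we abandon the construction. By the BK inequality, the probability that this ever happens is at most $4\eta^2$. If only one component meets $O$, call it $Y_i$. The sets $Y_i$ are connected and increasing, and they contain a vertex $x\in B(0,s/5)$.

\smallskip
\emph{Moves 2 and 3.} Take $U_2=B(0,5)$ and the target that Lemma~\ref{lem:fat} gives for $Y_1$ and $x$. If this move succeeds, then $Y_2$ is fat. Every translate of a path of $\mathcal G$ has a vertex whose height is at least $W/2$ in absolute value. Take $U_3=B(0,4r)$, and let $T_3$ be the set of points whose height is at least $W/2-\delta$ in absolute value. By Lemma~\ref{lem:hit} and Proposition~\ref{prop:moves}, each of the two moves succeeds with conditional probability at least $c$. Afterwards $Y=Y_3\subset B(0,4r)$ is fat and has vertical width at least $W/3$.

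\smallskip
\emph{The spread of the shifts.} Let $\Gamma\in\mathcal G$, $K=K(Y,\Gamma)$ and $m=m(Y,\Gamma)\ge c_2W$. We claim that each horizontal section of $K$ has diameter at most $8m/W$.

A horizontal shear changes neither cross products nor the diameters of horizontal sections. So we may assume that $Y$ has a vertical chord of length at least $W/3$. Then every chord $v$ of $\Gamma$ has $|v_1|\le3m/W$. The difference of two points of $K$ at equal height has the form $u-v$, where $u$ and $v$ are chords of $Y$ and $\Gamma$ with $|u_2|=|v_2|\le W+\delta$. Taking the cross product of $u$ with a chord of $\Gamma$ of height at least $W$ gives
\[
|u_1|\,W\le m+(W+\delta)\,3m/W\le5m .
\]
So $|u_1-v_1|\le8m/W$, as claimed.

Let $\mu$ be the height of a horizontal line that halves the area of $K$. By Lemma~\ref{lem:hit}(a) and the claim, the parts of $K$ above $\mu+W/32$ and below $\mu-W/32$ each have area at least $m/4$. Let $b(\Gamma)$ be $\mu$ plus the height of the lowest vertex of $\Gamma$. For $t$ in the upper part, $\Gamma+t$ has a vertex at height at least $b(\Gamma)+W+W/32$. For $t$ in the lower part, it has a vertex at height at most $b(\Gamma)-W/32$.

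\smallskip
\emph{Moves 4 and 5.} Since $|b(\Gamma)|\le6r$, there is a number $b$, depending on $Y$, such that with probability at least $c$ some open $\Gamma\in\mathcal G$ has $b(\Gamma)\in[b,b+W/1000]$. Take $U_4=U_5=B(0,16r)$ and
\[
T_4=\Big\{\text{height}\ge b+W+\frac W{32}-\delta\Big\},\qquad
T_5=\Big\{\text{height}\le b+\frac W{1000}-\frac W{32}+\delta\Big\}.
\]
By Lemma~\ref{lem:hit}(b) and Proposition~\ref{prop:moves}, each move succeeds with conditional probability at least $c$. If a target is not contained in $O$, we skip that move, since $x$ is then within $2s$ of it. If the construction is completed, the final set $Y_i\subset B(0,16r)$ is connected and has vertical width at least
\[
W+\frac W{16}-\frac W{1000}-4s-2\delta\ge\frac{21}{20}W .
\]

The probability that the construction is either completed or abandoned is at least $c\eta$. So it is completed with probability at least $c\eta-4\eta^2$, which is a positive constant for a small fixed $\eta$. The final set is open, except possibly for the vertex of $S$ when $|S|=1$. The state of that vertex has not been examined, and opening it costs a factor $p_c$.
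\end{proof}

Let $C$ be as in Proposition~\ref{prop:weak}. Call a frame \emph{good} if it equals $M/(C^2+C)$ for a balanced frame $M$. Lemma~\ref{lem:corridor} now gives the following.

\begin{cor}\label{cor:corridor}
There is $c_3>0$ such that the following holds in every good frame. Let $X$ be finite and connected, with diameter at least $1$. Let $U$ be the $1$-neighbourhood of a segment of length $l$ from a vertex of $X$ to a point $z$. Then $\PP(X\to B(z,1)\inn U)\ge c_3^{\,l+1}$.
\end{cor}

Let $\mathcal A_\Lambda$ be the event that $B(0,\Lambda)$ contains an open path of diameter at least $\Lambda/2$.

\begin{prop}[Strong RSW bound]\label{prop:strong}
For each $\e_1>0$ there are $\Lambda\ge1$ and $\e>0$ with the following property. If $\PP(\mathcal A_\Lambda)\ge1-\e$ in some good frame, then some frame is $(30,1-\e_1)$-steerable at $p_c$.
\end{prop}

\begin{proof}
Choose $\zeta\ge200$ so that $k=\lfloor\zeta/200\rfloor$ satisfies $(1-c_3^{31})^k\le\e_1/4$, and put $h_0=1000\zeta$. We then take $\Lambda$ large, and finally $\e$ small.

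\smallskip
\emph{Locating the path.} Given a path as in $\mathcal A_\Lambda$, let $a,b\in\Z^2$ be within distance $1$ of two vertices that realize its diameter. Let $z\in\Z^2$ be within distance $1$ of a vertex farthest from the line $ab$. Put $v=b-a$, so that $|v|\ge\Lambda/3$, and let $h$ be the distance from $z$ to the line $ab$. The path and the points $a,b,z$ lie in
\[
D=\{y\in B(a,2|v|):y\text{ is within }h+1\text{ of the line }ab\}.
\]
There are at most $(3\Lambda)^6$ triples $(a,b,z)$. By the square-root trick, we can fix one such that, with probability at least $1-\e'$, the region $D$ contains an open path meeting $B(a,1)$, $B(b,1)$ and $B(z,1)$. Here $\e'=\e^{1/(3\Lambda)^6}$.

\smallskip
\emph{Attaching the path.} Let $y,y'\in\{a,b,z\}$ with $|y-y'|\ge20$. Let $X$ be a path in $B(x,\zeta+1)$ from $x$ to the outside of $B(x,\zeta)$. Put $T=B(x+y'-y,2\zeta)$, and let $U$ be the $2\zeta$-neighbourhood of $D+x-y$. We claim that, for small $\e$,
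\begin{equation}\label{eq:attach}
\PP(X\not\to T\inn U)\le\e_1/2 .
\end{equation}

By the square-root trick, with probability at least $1-\e'^{1/4}$ the region $D$ contains an open path from $B(y,1)$ to $B(y',1)$ that first leaves the square $y+(-10,10)^2$ through one prescribed side. Suppose that this is the right side; the other cases are the same after rotating the picture.

Choose vertices $x_1,\dots,x_k$ of $X$ at mutual distance at least $100$. Choose connected sets $X^{(i)}\subset X\cap B(x_i,2)$ of diameter at least $1$ with $x_i\in X^{(i)}$. Let $F_i$ be the event in Corollary~\ref{cor:corridor} for $X^{(i)}$ and the segment from $x_i$ to $x_i+(0,30)$. These events are independent, so none of them occurs with probability at most $\e_1/4$.

On $F_i$, a first move from $X^{(i)}$ returns a connected set $X'$ within distance $2$ of the segment, which contains $x_i$ and meets $B(x_i+(0,30),1)$. Shift the event of the preceding paragraph so that $y$ goes to $x_i+(-5,15)$. The set $X'$ crosses the shifted square from bottom to top, and separates the disc around its centre from its right side. So the drawing of the shifted open path meets that of $X'$. This path lies in $U$ and ends in $T$. By Lemma~\ref{lem:touch} and Proposition~\ref{prop:moves},
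\[
\PP\big(F_i,\ X^{(i)}\not\to T\inn U\big)\le\e'^{\,\kappa c_1/4}.
\]
Summing over $i$ proves \eqref{eq:attach}.

\smallskip
\emph{The new frame.} If $h\ge h_0$, put $v'=z-a$. Otherwise let $v'$ be orthogonal to $v$, of length $100h_0$. Let $h'\ge h_0$ be the distance from $v'$ to the line $\R v$. In both cases $h'\le|v'|\le2|v|$. Compose the good frame with the linear map that sends $v$ to $(2,0)$ and $v'$ to $(0,2)$. Expanding a vector $\xi$ in the basis $v,v'$ shows that its new length satisfies
\begin{equation}\label{eq:new}
|\xi|_{\rm new}\le\frac{2|\xi|}{|v|}+\frac{6\operatorname{dist}(\xi,\R v)}{h'}\le\frac{10|\xi|}{h'}.
\end{equation}
So the result is a frame. Also, a connected set that contains $x$ and leaves the new unit disc around $x$ contains a path $X$ as in \eqref{eq:attach}.

For every unit vector $e$, one of the four vectors $(\pm2,0),(0,\pm2)$ has inner product at least $\sqrt2$ with $e$. It therefore suffices to show the following for each $\xi\in\{\pm v,\pm v'\}$: with probability at least $1-\e_1$, the path $X$ is joined to a vertex within new distance $0.4$ of $x+\xi$, using only vertices within new distance $30$ of $x$.

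For $\xi=\pm v$, and for $\xi=\pm v'$ when $h\ge h_0$, this follows from \eqref{eq:attach} and \eqref{eq:new}. Indeed, the points of $U-x$ have length at most $5|v|$ and lie within $3h'$ of $\R v$.

It remains to treat $\xi=\pm v'$ when $h<h_0$. Make a first move from $X$ with the sets $T,U$ of \eqref{eq:attach} for $(y,y')=(a,b)$. It fails with probability at most $\e_1/2$. Otherwise it returns a connected set $X_1$ that lies within $3h_0$ of the line $x+\R v$ and leaves $B(x,|v|/2)$. This set has $k'=\lfloor|v|/(10^5h_0)\rfloor$ vertices in $B(x,|v|/50)$ at mutual distance at least $500h_0$. From each, draw a segment with displacement $\xi$. The $1$-neighbourhoods of these segments are disjoint. By \eqref{eq:new}, they lie within new distance $30$ of $x$, and the unit discs at their ends lie within new distance $0.4$ of $x+\xi$. By Corollary~\ref{cor:corridor} and Proposition~\ref{prop:moves}, a second move aimed at the union of these discs fails with conditional probability at most $(1-c_3^{100h_0+1})^{\kappa k'}$. This is at most $\e_1/2$ when $\Lambda$ is large.
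\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
Apply Proposition~\ref{prop:strong} with $\e_1=\e_*(30)/2$. By Proposition~\ref{prop:criterion}, $\PP(\mathcal A_\Lambda)<1-\e$ in every good frame. Divide a good frame by $10\Lambda$. By Lemma~\ref{lem:balanced}, this produces frames of every large area. We check \eqref{eq:box} in such a frame for $Q=[0,a]\times[0,b]$; the argument is the same for its isometric copies.

For the lower bound, take a fixed connected set $X$ near $(-1/2,b/2)$ whose diameter in the good frame is between $1$ and $3$. Apply Corollary~\ref{cor:corridor} to a segment from $X$ to $(a+1,b/2)$. The resulting event contains an open crossing of $Q$ and has probability at least $c^{\,a}$.

For the upper bound, a crossing of $Q$ contains an open path of diameter at least $1/20$ in one of $O(b)$ discs of radius $1/10$, centred at points of $M\Z^2$ along the left side of $Q$. Each disc contains no such path with probability at least $\e$. By Harris's inequality, none of them does with probability at least $c^{\,b}$.
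\end{proof}

\appendix
\section{Construction of a random crossing}

We prove Proposition~\ref{prop:moves}. Conditioning on the chosen paths will tilt the product measure by a weight that a single vertex can reduce only by a bounded factor. We first show that such a tilt cannot prevent connections. The induction below adapts the one in \cite{WY}.

\begin{lem}\label{lem:tilt}
Let $H$ be a finite graph, $Z$ a set of its vertices, and $0<\lambda<1$. Let $\Phi\ge0$ be a function of the site configuration on $H$. Suppose that opening one vertex $v$ multiplies $\Phi$ by at least $\lambda$, and leaves $\Phi$ unchanged if the resulting open cluster of $v$ misses $Z$. For a set $T$ of vertices, let $N_T$ be the event that no open path joins $T$ to $Z$. Then, under any product measure,
\[
\EE[\Phi\mathbf 1_{N_T}]\le\PP(N_T)^{\lambda/2}\,\EE[\Phi].
\]
\end{lem}

\begin{proof}
Let $\EE_q$ and $\PP_q$ refer to the measure in which each $v$ is \emph{closed} with probability $q_v$. Put $k=1/(1-\lambda)$. We prove that
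\begin{equation}\label{eq:ind}
\EE_{qr}[\Phi\mathbf 1_{N_T}]\le\PP_q(N_T)^{\lambda/2}\,\EE_{qr^k}[\Phi]
\end{equation}
for all $T$, all $q\in[0,1]^H$, and all $r\in(0,1]^H$ with $r_v=1$ outside $T$. Products and powers are taken coordinatewise. The lemma is the case $r\equiv1$.

We use induction on the number of $v$ with $0<q_v<1$. We may assume that $\PP_q(N_T)>0$, since otherwise the left side vanishes. If $v\in T$ has $q_v=0$, then $v\notin Z$, and adding its neighbours to $T$ changes $N_T$ only on a null set. So we may also assume that all neighbours of such vertices are in $T$.

\smallskip
\emph{Case 1: every $v\in T$ has $q_v\in\{0,1\}$.} Then $\PP_q(N_T)=1$. Let $T'=\{v\in T:q_v=1\}$. The three measures in \eqref{eq:ind} agree outside $T'$. Condition on the states there, and let $\omega$ be the configuration in which $T'$ is closed. Call $v\in T'$ \emph{critical} if it lies in $Z$ or has a neighbour joined to $Z$ by an open path of $\omega$.

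On an open path from $T$ to $Z$, the last vertex in $T$ is critical. So $N_T$ holds exactly when all critical vertices are closed. Opening non-critical vertices of $T'$ does not change $\Phi$, and opening $j$ critical vertices afterwards multiplies it by at least $\lambda^j$. Hence, conditionally, the left side of \eqref{eq:ind} equals $\Phi(\omega)\prod r_v$, where the product is over the critical vertices. The right side is at least $\Phi(\omega)\prod\big((1-\lambda)r_v^k+\lambda\big)$. The weighted AM--GM inequality gives $(1-\lambda)r_v^k+\lambda\ge r_v$.

\smallskip
\emph{Case 2: some $v\in T$ has $t=q_v\in(0,1)$.} Let $h=\PP_q(N_T)$. Write $xh$ and $yh$ for the values of this probability when $v$ is closed and open, respectively. Then $1\le x\le1/t$ and $y=(1-tx)/(1-t)$.

Let $a(\tau)$ and $b(\tau)$ be the expectations on the left and right of \eqref{eq:ind} when the probability that $v$ is closed is replaced by $\tau$. Both are affine in $\tau$. Put $\beta=x^{(1-\lambda)/2}$, so that $1\le\beta\le1/t$ and $\beta^k=\beta x^{\lambda/2}=\sqrt x$. Apply the induction hypothesis twice: once with $(q_v,r_v)$ replaced by $(1,r_v/\beta)$, and once with $q_v$ replaced by $0$. This gives
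\begin{align*}
a(tr_v)&=t\beta\,a(r_v/\beta)+(1-t\beta)\,a(0)\\
&\le h^{\lambda/2}\Big[t\sqrt x\;b\big((r_v/\beta)^k\big)+(1-t\beta)\,y^{\lambda/2}\,b(0)\Big].
\end{align*}
Also $b(tr_v^k)=t\sqrt x\,b((r_v/\beta)^k)+(1-t\sqrt x)\,b(0)$. So it remains to check that
\[
(1-t\beta)\,y^{\lambda/2}\le1-t\sqrt x .
\]
This is clear if $y=0$. Otherwise the function
\[
\psi(\sigma)=-\frac{d}{d\sigma}\log(1-tx^\sigma)=\log x\sum_{j\ge1}t^jx^{j\sigma}
\]
is nondecreasing and convex on $[0,1]$. Therefore
\[
\log\frac{1-t\beta}{1-t\sqrt x}=\int_{(1-\lambda)/2}^{1/2}\psi\le\frac\lambda2\,\psi(1/2)\le\frac\lambda2\int_0^1\psi=-\frac\lambda2\log y .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moves}]
We first describe move $i$, using the random path of \cite{Feng}. Take the subgraph induced by $X_{i-1}\cup U_i$. Add a path of $|X_{i-1}|$ new vertices, and join these to the vertices of $X_{i-1}$ by a matching. Call the result $H_i$; its degrees are at most $d=\Delta+1$. Declare the new vertices and $X_{i-1}$ open.

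If the move succeeds, start at the first new vertex. At each step, go to a neighbour chosen uniformly among those that are joined to $T_i$ by an open path avoiding the vertices already visited. Stop on reaching $T_i$. Let $X_i$ be the union of $X_{i-1}$ and the vertices of $G$ on the resulting path. It has the required properties. The history records the whole path.

Let $\gamma=(\gamma_0,\dots,\gamma_l)$ be a possible outcome. If $\gamma$ is open, it is chosen with probability $\Phi_i=\prod_{j<l}1/n_j$, where $n_j\ge1$ is the number of options at $\gamma_j$. A neighbour of $\gamma_j$ that lies later on $\gamma$ is always an option. A neighbour $y\notin\gamma$ is an option exactly when it is open and its open cluster in $H_i\setminus\gamma$ either meets $T_i$ or is adjacent to some $\gamma_{j'}$ with $j'>j$.

Now open one vertex $v\notin\gamma$. This merges $v$ with at most $d$ clusters of $H_i\setminus\gamma$. It creates at most $d$ options with $y=v$. An old cluster can acquire new options only at the last vertex of $\gamma$ adjacent to it, so it acquires at most $d$. Each new option at most doubles one of the numbers $n_j$. Hence $\Phi_i$ is multiplied by at least $\lambda_0=2^{-d^2-d}$. If the new cluster of $v$ is not adjacent to $\gamma$, then $\Phi_i$ does not change.

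We can take $\kappa_1=1$. Let $m\ge1$, and fix a history of $m$ successful moves. Given this history, $X_m\setminus X_0$ is open, and the states outside $X_m$ follow the product measure weighted by $\Phi=\Phi_1\cdots\Phi_m$. Let $H$ be the graph induced by $U_{m+1}\setminus X_m$, and let $Z$ be the set of its vertices that have a neighbour in $X_m$. Since the sets $U_i$ increase, $\Phi$ depends only on the states in $H$. An open cluster of $H$ that misses $Z$ cannot be part of a cluster adjacent to any of the chosen paths. So $\Phi$ satisfies the hypotheses of Lemma~\ref{lem:tilt} with $\lambda=\lambda_0^m$.

If $T_{m+1}$ meets $X_m$, then move $m+1$ cannot fail. Otherwise it fails exactly on the event $N_T$ with $T=T_{m+1}\cap H$. The lemma gives the result with $\kappa_{m+1}=\lambda_0^m/2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BS} D. Basu and A. Sapozhnikov. Crossing probabilities for critical Bernoulli percolation on slabs. arXiv:1512.05178.
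\bibitem{DNS} M. Damron, C. M. Newman and V. Sidoravicius. Absence of site percolation at criticality in $\Z^2\times\{0,1\}$. arXiv:1211.4138.
\bibitem{DST} H. Duminil-Copin, V. Sidoravicius and V. Tassion. Absence of infinite cluster for critical Bernoulli percolation on slabs. \emph{Comm. Pure Appl. Math.} 69 (2016), 1397--1411.
\bibitem{Feng} Y. Feng. Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher. arXiv:2612.24674.
\bibitem{Gri} G. Grimmett. \emph{Percolation}, second edition. Springer, 1999.
\bibitem{GM} G. Grimmett and J. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430 (1990), 439--457.
\bibitem{KN} G. Kozma and S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.
\bibitem{Led} J. Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on $\Z^d$ in all dimensions $d\ge2$. Lean 4 formalization produced by Anthropic's Claude, 2026.
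\bibitem{MT} S. Martineau and V. Tassion. Locality of percolation for Abelian Cayley graphs. \emph{Ann. Probab.} 45 (2017), 1247--1277.
\bibitem{NTW} C. M. Newman, V. Tassion and W. Wu. Critical percolation and the minimal spanning tree in slabs. arXiv:1512.09107.
\bibitem{OAI} OpenAI. Critical bond and site percolation on the cubic lattice; No percolation at criticality on quasi-transitive graphs. Preprints, github.com/openai/math, 2026.
\bibitem{WY} W. Wu and S. Yang. A new proof for $\theta(p_c)=0$. arXiv:2612.32129.
\end{thebibliography}

\end{document}
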